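\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb R)}
\newcommand{\id}{\operatorname{id}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\DC}{\mathrm{DC}}\newcommand{\e}{\epsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Sharp thresholds for conjugacy to rotations]{Sharp thresholds for the conjugacy of $\SL$ cocycles to rotations, at every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular a one-frequency $\SL$ cocycle close to a constant must be in order to be conjugate to a cocycle of rotations, with no condition on the frequency. In finite regularity the threshold is the Diophantine exponent of the fibered rotation number. In the analytic category it is an explicit width of the strip of analyticity, which can be twice what the Diophantine theory suggests. In particular, the Dinaburg--Sinai theorem extends to all irrational frequencies for $C^r$ potentials with $r>1$, and not for $C^1$ potentials.
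\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$, let $\alpha$ be irrational, and let $A:\T\to\SL$ be continuous and homotopic to a constant. The cocycle $(\alpha,A)$ is the map $(x,w)\mapsto(x+\alpha,A(x)w)$ of $\T\times\R^2$. The examples to keep in mind are
\[
A(x)=S_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
\]
which encode the eigenvalue equation of the Schr\"odinger operator
\[
(Hu)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n.
\]
Write $R_\theta$ for the rotation of angle $2\pi\theta$. The cocycle is \emph{conjugate to rotations} if $B(x+\alpha)A(x)B(x)^{-1}=R_{\phi(x)}$ for some continuous $B$ and $\phi$. Its iterates are then bounded.

Avila, Fayad and Krikorian \cite{AFK} discovered that analytic cocycles close to a constant are frequently conjugate to rotations, however Liouvillean $\alpha$ may be. Our purpose is to find the range of validity of this phenomenon. For Schr\"odinger cocycles the answer is as follows.

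\begin{thm}\label{schr}
\begin{enumerate}
\item Let $r>1$ and $\e>0$. If $\|v\|_{C^r}$ is small enough, depending only on $r$ and $\e$, then for every irrational $\alpha$ the set of $E\in[-2,2]$ such that $(\alpha,S_{v,E})$ is conjugate to rotations has measure at least $4-\e$.
\item For a generic $(\alpha,v)\in\T\times C^1(\T,\R)$, the Lyapunov exponent of $(\alpha,S_{v,E})$ is positive for almost every $E$.
\end{enumerate}
\end{thm}

\begin{rem}
In case (1), $H$ has some absolutely continuous spectrum for every $x$, by \cite{S}. In case (2), it has none for almost every $x$, and the energies with a conjugacy to rotations form a null set. By the Kuratowski--Ulam theorem, for generic $\alpha$ this happens for arbitrarily $C^1$-small $v$. Statement (2) was known with $C^0$ in place of $C^1$, and then for every irrational $\alpha$ \cite{AD}.
\end{rem}

We recall the earlier work before stating the precise results. Let $\rho=\rho(\alpha,A)$ be the fibered rotation number, and put
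\[
\eta_k=\|2\rho-k\alpha\|_\T,\qquad \delta(\alpha,\rho)=\limsup_{|k|\to\infty}\frac{-\ln\eta_k}{2\pi|k|}.
\]
We call $\rho$ \emph{nonresonant} if no $\eta_k$ vanishes. We write $\rho\in\DC_\alpha(\gamma,\tau)$ if $\eta_k\ge\gamma\max(1,|k|)^{-\tau}$ for all $k$. Since $\{k\alpha\}_{|k|\le q}$ is $1/q$-dense for every denominator $q$ of $\alpha$, this forces $\tau\ge1$. Let $\Delta_h=\{|\Im x|<h\}$, and let $\|\cdot\|_h$ be the supremum norm on $\Delta_h$.

For Diophantine $\alpha$ the analytic theory goes back to Dinaburg--Sinai \cite{DS}, Herman \cite{H} and Eliasson \cite{E}. Its sharp form is due to Ge, You and Zhou \cite{GYZ}, who confirmed a conjecture of Jitomirskaya: a cocycle that is subcritical on $\Delta_h$ is reducible if $h>\delta(\alpha,\rho)$. For arbitrary $\alpha$, the theorems of \cite{AFK} and of Hou--You \cite{HY} assume polynomial lower bounds on the small divisors attached to $\rho$. They were extended to ultradifferentiable classes in \cite{CGYZ}. Argentieri and Fayad \cite{AF} reached finite regularity: they obtain a $C^{r_0}$ conjugacy from closeness in $C^{50r_0}$, for $r_0\ge200$.

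Let $C^r_*$ be the H\"older--Zygmund class. It is $C^r$ when $r$ is not an integer, and it contains $C^r$ otherwise.

\begin{thm}\label{finite}
\begin{enumerate}
\item For $r>\tau\ge1$ there are $c,C>0$ with the following property. Let $\alpha$ be irrational, let $\rho(\alpha,A)\in\DC_\alpha(\gamma,\tau)$, and assume that $\e=\|A-R_\theta\|_{C^r_*}\le c\gamma$ for some $\theta$. Then $B(x+\alpha)A(x)B(x)^{-1}=R_{\phi(x)}$, where
\[
\|B-\id\|_{C^{r-\tau}_*}\le C\e/\gamma,\qquad \|\phi-\theta\|_{C^r_*}\le C\e .
\]
\item Let $\alpha$ be irrational, $\rho$ nonresonant, and $\liminf_{|k|\to\infty}|k|^r\eta_k=0$. Then arbitrarily $C^r$-close to $R_\rho$ there is a cocycle with rotation number $\rho$ and unbounded iterates.
\end{enumerate}
\end{thm}

In the analytic category the threshold involves the continued fraction of $\alpha$. For $k\ne0$ let $p/q$ be the last convergent of $\alpha$ with $q\le|k|$, and define
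\begin{equation}\label{hc}
\Theta_k=\eta_k\Big(\eta_k+|k|\,\Big|\alpha-\frac pq\Big|\Big)^{2\fl{|k|/q}},\qquad
h_c(\alpha,\rho)=\limsup_{|k|\to\infty}\frac{-\ln\Theta_k}{2\pi|k|}.
\end{equation}
We say that $(\alpha,A)$ is \emph{almost reducible on $\Delta_h$} if, for every $h'<h$, conjugacies $\T\to\mathrm{PSL}(2,\R)$ that extend holomorphically to $\Delta_{h'}$ bring $A$ arbitrarily $\|\cdot\|_{h'}$-close to constant rotations. Such a cocycle is subcritical on $\Delta_h$, meaning that its iterates grow subexponentially on every smaller strip. The converse is Avila's almost reducibility theorem \cite{A1,A2}; see also \cite{G}. We use the converse only to interpret the hypothesis of our Main Theorem.

\begin{thm}\label{main}
Let $\alpha$ be irrational, $\rho$ nonresonant, $h>0$ and $h_c=h_c(\alpha,\rho)$.
\begin{enumerate}
\item If $h>h_c$, every cocycle with rotation number $\rho$ that is almost reducible on $\Delta_h$ is conjugate to rotations. The conjugacy can be taken holomorphic on $\Delta_{\bar h}$, for any $\bar h<h-h_c$.
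\item If $h<h_c$, then arbitrarily $\|\cdot\|_h$-close to $R_\rho$ there is a cocycle with rotation number $\rho$ that is almost reducible on $\Delta_h$ and has unbounded iterates.
\end{enumerate}
\end{thm}

We will see that $\delta\le h_c\le2\delta$, that $h_c=\delta$ when $\ln q_{n+1}=o(q_n)$, and that $h_c=2\delta>0$ for some $(\alpha,\rho)$. So the condition $h>\delta$ of \cite{GYZ} is not sufficient for all frequencies, while $h>2\delta$ is, and the factor $2$ is optimal. The next statement is the corresponding uniform result.

\begin{thm}\label{local}
Let $\delta\ge0$ and $0<\bar h<h-2\delta$. There are $c,C>0$ with the following property. Let $\alpha$ be irrational, let $\eta_k\ge\gamma e^{-2\pi\delta|k|}$ for all $k$, and assume that $\e=\|A-R_\theta\|_h\le c\gamma^4$. Then $B(x+\alpha)A(x)B(x)^{-1}=R_{\phi(x)}$, with $\|B-\id\|_{\bar h}+\|\phi-\theta\|_{\bar h}\le C\e^{1/3}$.
\end{thm}

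The hypothesis of \cite[Theorem 1.3]{AFK} is that $\|2q_i\rho\|_\T>\varepsilon\max\{q_{i+1}^{-\nu},q_i^{-\tau}\}$ for all $i$, with $\nu<1/2$. It gives a polynomial lower bound on $\eta_k$: use $\|2q_i\rho\|_\T\le q_i\eta_k+|k|/q_{i+1}$ with the least $i$ such that $q_{i+1}^{1-\nu}\ge2|k|/\varepsilon$. It is therefore covered by Theorem \ref{local}, with $\delta$ as small as we like.

\medskip\noindent\emph{Proof of Theorem \ref{schr}(1).}
Write $E=2\cos2\pi\theta$, with $\theta$ in a compact interval $I\subset(0,1/2)$. A constant conjugacy depending smoothly on $\theta$ takes $S_{v,E}$ to $R_\theta A_\theta$, where $A_\theta-\id$ and $\partial_\theta A_\theta$ are $O(\|v\|_{C^r})$. Fix $1<\tau<r$ and put $\gamma=\|v\|_{C^r}^{1/2}$. Let $X$ be the compact set of $\theta\in I$ whose rotation number $\rho(\theta)$ lies in $\DC_\alpha(\gamma,\tau)$.

The function $\rho(\theta)=\theta+O(\gamma^2)$ is continuous, and the complement of $\DC_\alpha(\gamma,\tau)$ has measure $O(\gamma)$. Hence $|\rho(X)|\ge|I|-O(\gamma)$. For $\theta\in X$, Theorem \ref{finite} gives a conjugacy $B=\id+O(\gamma)$ to some $R_\phi$. The same $B$ takes the cocycle with parameter $\theta'$ to $R_{\phi+\theta'-\theta}(\id+O(\gamma|\theta'-\theta|))$. By \eqref{rot} below, $\rho$ is $(1+O(\gamma))$-Lipschitz on $X$. Thus $|X|\ge|I|-O(\gamma)$. \qed

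\subsection{Further remarks}

\subsubsection{The size of $h_c$}
In \eqref{hc}, let $\bar k\equiv k \pmod q$ with $|\bar k|\le q/2$. Then
\begin{equation}\label{bar}
\eta_{\bar k}\le2\big(\eta_k+|k|\,|\alpha-p/q|\big),
\end{equation}
and this gives $h_c\le2\delta$. For $q\ge2$ the bracket in \eqref{hc} lies between $\|q\alpha\|_\T$ and $1$. So $h_c\ge\delta$, with equality if $\ln q_{n+1}=o(q_n)$.

To obtain $h_c=2\delta$, choose $\alpha$ so that for $n=3,6,9,\dots$
\[
q_{n+1}\asymp e^{q_n},\qquad q_{n+2}\asymp e^{2nq_n},\qquad q_{n+3}\asymp q_{n+2}^2 .
\]
Put $b_n=n$, $b_{n+1}=1$, $b_{n+2}=\fl{q_{n+3}/2q_{n+2}}$, $2\rho=\sum b_i(q_i\alpha-p_i)$ and $k_i=\sum_{l\le i}b_lq_l$. Then $k_{n-1}\sim q_n/2$, $k_n\sim nq_n$ and $\eta_{k_n}\asymp e^{-2nq_n}$. Let $k\ne k_n$ satisfy $q_n/3\le|k|<q_{n+3}/3$.
\begin{itemize}
\item If $|k|\ge q_{n+1}^{1/2}$, comparison with $k_{n+2}$ gives $\eta_k\ge c/q_{n+3}=e^{-o(|k|)}$.
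\item Otherwise, comparison with $k_n$ gives $\eta_k\ge c/q_n$, unless $k\equiv k_n\pmod{q_n}$. In that case $|k|\ge(\frac12-o(1))q_n$ and $\eta_k\ge ce^{-q_n}$.
\end{itemize}
Hence $\delta=1/\pi$, whereas $-\ln\Theta_{k_n}\sim4k_n$, so $h_c=2/\pi$. For recent work on the combined effect of the two kinds of resonances in the almost Mathieu operator, see \cite{HW}.

\subsubsection{Methods}
The scheme for Theorem \ref{finite} uses analytic smoothing \cite{Z} and converges only linearly, in the manner of R\"ussmann and P\"oschel \cite{P}. As in \cite{KWYZ}, we exploit the fact that only the imaginary part of a coboundary has to be small. The new point is the dichotomy of Lemma \ref{arith}.

The analytic scheme rests on the combination of nonresonant elimination and Floquet theory due to Hou and You \cite{HY}. The new point is the weighted estimate of the Floquet conjugacy in \S\ref{sharp}. The counterexamples use the Anosov--Katok method, whose application to the case $h<\delta$ is known (see \cite{GYZ}). They also use Ince's Wronskian argument, and a product of Salem--Zygmund type.

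\subsubsection{What is left open}
We do not settle the borderline case $h=h_c$, nor the case $r=\tau$ for $\rho\in\DC_\alpha(\gamma,\tau)$. We also do not claim that the regularity obtained for the conjugacies is optimal.

\section{Notations and preliminaries}

\subsection{Matrices}
We have $R_\theta=e^{2\pi\theta J}$ with $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $\Xi=\left(\begin{smallmatrix}1&-i\\-i&-1\end{smallmatrix}\right)$ and $f^*(x)=\overline{f(\bar x)}$, and put $\Pi(f)=f\Xi+f^*\overline\Xi$. A real-symmetric function with values in $\mathrm{sl}(2,\mathbb C)$ is uniquely of the form
\[
F=2\pi gJ+\Pi(f),\qquad g=g^*.
\]
We call $g$ its \emph{Abelian} part and $f$ its \emph{non-Abelian} part. For $\phi=\phi^*$ we have $\Ad(R_\phi)\Pi(f)=\Pi(e^{4\pi i\phi}f)$. The supremum norm on the real circle is $\|\cdot\|_0$.

\subsection{The fibered rotation number}
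We refer to \cite{H} for the definition. The number $\rho(\alpha,A)$ is continuous in $A$. A conjugacy homotopic to $R_{dx/2}$ adds $d\alpha$ to $2\rho$, modulo $1$. Since $\rho$ is a mean angular displacement, for $A'$ near $\id$ we have
\begin{equation}\label{rot}
\big\|\rho(\alpha,R_\phi A')-\hat\phi(0)\big\|_\T\le C\|A'-\id\|_0 .
\end{equation}

\subsection{Continued fractions}
If $p/q$ is a convergent of $\alpha$ and $Q$ is the next denominator, then $\beta=q\alpha-p$ satisfies $1/(2Q)<|\beta|<1/Q$.

\subsection{Linear systems on the two-torus}\label{flows}
Let $\xi=(x,t)\in\T^2$, $\omega=(\alpha,1)$ and $\partial=\alpha\partial_x+\partial_t$. Fourier modes are written $m=(k,l)$, with $e_m=e^{2\pi im\cdot\xi}$. The letter $k$ always denotes the first coordinate of $m$. We use the Banach algebra norms
\[
|f|_h=\sum_m|\hat f(m)|e^{2\pi h|k|},\qquad |2\pi gJ+\Pi(f)|_h=|g|_h+|f|_h .
\]
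A \emph{system} is a map $G:\T^2\to\mathrm{sl}(2,\R)$, which stands for the equation $\dot z=G(\xi)z$, $\dot\xi=\omega$. Its rotation number $\rho(G)\in\R$ is the mean number of turns per unit time. It satisfies $|\rho(2\pi\theta J+F)-\theta|\le C\sup\|F\|$.

A map $W:\T^2\to\mathrm{PSL}(2,\R)$ conjugates $G$ to $(\partial W)W^{-1}+WGW^{-1}$. If $W$ is homotopic to $R_{m\cdot\xi/2}$, this adds $m\cdot\omega$ to $2\rho(G)$, and we call $k$ the degree of $W$. For example, $R_\psi$ changes $(g,f)$ into $(g+\partial\psi,e^{4\pi i\psi}f)$. The time-one map from $\{t=0\}$ is a cocycle over $\alpha$, with rotation number $\rho(G)$ modulo $1$. The map $W(\cdot,0)$ conjugates the time-one maps, up to sign.

Conversely, let $A=R_\theta e^F$, and let $b$ be a smooth bump function on $(0,1)$ with integral $1$. Then $A$ is the time-one map of
\[
G(x,t)=2\pi\theta J+b(t)\Ad(R_{t\theta})F(x-t\alpha),\qquad 0\le t\le1 .
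\]
Moreover $|G-2\pi\theta J|_{h'}\le C(h,h')\|F\|_h$ for $h'<h$. We call $G$ the suspension of $A$. It is an elementary substitute for the embedding theorem of \cite{YZ}.

\section{Finite regularity}

In this section $\rho\in\DC_\alpha(\gamma,\tau)$ with $\tau\ge1$, and $\eta(K)=\min_{|k|\le K}\eta_k$.

\subsection{The linearized equation above a cocycle of rotations}

\begin{lem}\label{mult}
Let $P$ be a trigonometric polynomial such that $\|k\alpha-\zeta\|_\T\ge\eta>0$ whenever $\hat P(k)\ne0$. The solution of $w-e^{-2\pi i\zeta}w(\cdot+\alpha)=P$ with the same spectrum as $P$ satisfies $\|w\|_h\le C\eta^{-1}\|P\|_h$ for every $h$.
\end{lem}

\begin{proof}
Let $u(t)=(1-e^{-2\pi it})/\max(|1-e^{2\pi it}|,2\sin\pi\eta)^2$. It equals $(1-e^{2\pi it})^{-1}$ for $\|t\|_\T\ge\eta$, so
\[
w=\sum_j\hat u(j)e^{-2\pi ij\zeta}P(\cdot+j\alpha).
\]
We have $\|u\|_{L^2}\le C\eta^{-1/2}$ and $\|u'\|_{L^2}\le C\eta^{-3/2}$. The Cauchy--Schwarz inequality, applied separately to $|j|\le1/\eta$ and $|j|>1/\eta$, gives $\sum|\hat u(j)|\le C/\eta$.
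\end{proof}

\begin{lem}\label{arith}
Let $1\le L\le K$. Either $\eta(K)\ge\gamma L^{-\tau}/2$, or $\|k\alpha\|_\T\ge\gamma L^{1-\tau}/(2K)$ for all $0<k\le L$.
\end{lem}

\begin{proof}
Suppose that $\eta_j<\gamma L^{-\tau}/2$ with $|j|\le K$. Write $j=ak+j'$ with $|j'|<k$ and $|a|\le K/k$. Then
\[
\gamma k^{-\tau}\le\eta_{j'}\le\tfrac12\gamma k^{-\tau}+(K/k)\|k\alpha\|_\T .
\]
So $\|k\alpha\|_\T\ge\gamma k^{1-\tau}/(2K)$, and we conclude because $\tau\ge1$.
\end{proof}

Let $M$ be a large even integer, $h_n=2^{-n}$ and $K_n=M2^n$. Let $\mathcal V_n$ be the de la Vall\'ee Poussin operator with values in polynomials of degree at most $K_n$. The inequalities of Jackson and Cauchy give
\begin{equation}\label{vp}
\|\mathcal V_nf\|_{h_n}\le3\|f\|_{h_n},\qquad\|f-\mathcal V_nf\|_{h_{n+1}}\le CM^{-1}\|f\|_{h_n}.
\end{equation}

\begin{lem}\label{twist}
Let $\phi=\theta+\sum_{m<n}g_m$, where $g_m$ is a real trigonometric polynomial of degree at most $K_m$. Assume that
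\[
\|g_m\|_{h_m}\le b_m\gamma K_m^{-\tau},\qquad|\hat\phi(0)-\rho|\le b_n\gamma K_n^{-\tau},\qquad\sum_{m\le n}b_m\le1/M .
\]
Then for every $f$ there is $y$ such that, with $C$ absolute,
\[
\|y\|_{h_n}\le C\gamma^{-1}K_n^\tau\|f\|_{h_n},\qquad
\|y-e^{-4\pi i\phi}y(\cdot+\alpha)-f\|_{h_{n+1}}\le CM^{-1}\|f\|_{h_n}.
\]
\end{lem}

\begin{proof}
Let $\eta=\eta(K_n)\ge\gamma K_n^{-\tau}$, and apply Lemma \ref{arith} with $L=K_m$ and $K=K_n$. In the first alternative, $\|g_m-\hat g_m(0)\|_{h_n}\le4b_m\eta$. In the second, Lemma \ref{mult} gives a real polynomial $\psi_m$ of degree at most $K_m$ with
\[
\psi_m(\cdot+\alpha)-\psi_m=g_m-\hat g_m(0),\qquad\|\psi_m\|_{h_m}\le Cb_mK_n/K_m .
\]
Bernstein's inequality gives $\|\psi_m'\|_{h_m}\le Cb_mK_n$, so $|\Im\psi_m|\le CMb_m$ on $\Delta_{h_n}$. Summing over $m$, we obtain
\[
\phi=\rho+\chi+\psi(\cdot+\alpha)-\psi,\qquad\|\chi\|_{h_n}\le C\eta/M,\qquad\|e^{\pm4\pi i\psi}\|_{h_n}\le C .
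\]
Put $\tilde f=e^{-4\pi i\psi}f$, and solve $w-e^{-4\pi i\rho}w(\cdot+\alpha)=\mathcal V_n\tilde f$ by Lemma \ref{mult}. Then $\|w\|_{h_n}\le C\|f\|_{h_n}/\eta$. For $y=e^{4\pi i\psi}w$, the error is
\[
e^{4\pi i\psi}\big(\mathcal V_n\tilde f-\tilde f+(1-e^{-4\pi i\chi})e^{-4\pi i\rho}w(\cdot+\alpha)\big),
\]
which has the required size by \eqref{vp}.
\end{proof}

\subsection{Proof of Theorem \ref{finite}(1)}
We use the classical characterization of $C^r_*$ for $r>0$ (see \cite{Z}). A function has norm $O(\e)$ if and only if it is a sum of real-symmetric functions whose $n$-th term is $O(\e h_n^r)$ on $\Delta_{h_n}$. Apply this to $\log(R_{-\theta}A)$, exponentiate the partial sums and multiply by $R_\theta$. We get cocycles $A_n$, with $\|A_0-R_\theta\|_{h_0}\le C\e$ and
\[
\|A_{n+1}-A_n\|_{h_{n+1}}+\|A-A_n\|_0\le C\e h_n^r .
\]
We choose $M$ and $D$ large, depending on $r$, and then $c$ small. Constants $C$ do not depend on $M$ or $D$. Put $e_n=D\e h_n^r$ and $b_n=C_0e_nK_n^\tau/\gamma$, where $C_0$ is a large absolute constant. Since $r>\tau$, we have $\sum b_n\le1/M$ for $c$ small.

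We construct by induction real-symmetric maps with
\[
B_n(\cdot+\alpha)A_nB_n^{-1}=R_{\phi_n}e^{F_n},\qquad\|F_n\|_{h_n}\le e_n,\qquad\phi_n=\theta+\sum_{m<n}g_m .
\]
Here $\deg g_m\le K_m$, $\|g_m\|_{h_m}\le C_0e_m$, $B_0=\id$ and $B_{m+1}=e^{Y_m}B_m$, with $\|Y_m\|_{h_m}\le Cb_m$. In particular $B_n$ and $R_{\phi_n}$ have norm at most $2$.

On the real circle, $B_n$ conjugates $A$ itself to $R_{\phi_n}(\id+O(e_n))$. By \eqref{rot}, $|\hat\phi_n(0)-\rho|\le C_0e_n$ for the lift of $\rho$ near $\theta$. So Lemma \ref{twist} applies to $\phi_n$. Write $F_n=2\pi gJ+\Pi(f)$, take $y$ from that lemma, and set $Y_n=\Pi(y)$ and $g_n=\mathcal V_ng$. Then
\[
e^{Y_n(\cdot+\alpha)}R_{\phi_n}e^{F_n}e^{-Y_n}=R_{\phi_n}e^{Y_n+T}e^{F_n}e^{-Y_n},\qquad T=\Pi\big(e^{-4\pi i\phi_n}y(\cdot+\alpha)-y\big).
\]
On $\Delta_{h_{n+1}}$ we have $T=-\Pi(f)+O(e_n/M)$.

The analytic map $(Y,T,F)\mapsto\log(e^{Y+T}e^Fe^{-Y})-T-F$ has no linear part and vanishes when $T=F=0$. Its value here is therefore $O(e_nb_n)=O(e_n/M)$. With \eqref{vp}, the conjugated cocycle equals $R_{\phi_n+g_n}(\id+O(e_n/M))$. Replacing $A_n$ by $A_{n+1}$, we get
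\[
\|F_{n+1}\|_{h_{n+1}}\le Ce_n/M+Ce_n/D\le2^{-r}e_n=e_{n+1}.
\]
This closes the induction.

Finally, $\|B_{n+1}-B_n\|_{h_n}=O(\gamma^{-1}\e h_n^{r-\tau})$ and $\|g_n\|_{h_n}=O(\e h_n^r)$. So $B=\lim B_n$ and $\phi=\lim\phi_n$ have the stated properties. \qed

\section{The inductive step in the analytic category}

We work with systems, as in \S\ref{flows}. The following lemma is the nonresonant elimination of \cite{HY}, with a smallness condition that is linear in $\kappa$.

\begin{lem}\label{elim}
Let $\mathcal L$ be a Lie algebra of systems, defined by prescribing the allowed Abelian and non-Abelian modes. Assume that it is complete for a weighted $\ell^1$ norm on Fourier coefficients with $|[F,F']|\le C|F||F'|$. Let $F\in\mathcal L$ with $|F|\le c\kappa$. Then there are $Y,\tilde F\in\mathcal L$ such that $e^Y$ conjugates $2\pi\theta J+F$ to $2\pi\theta J+\tilde F$, and
\[
|Y|\le C|F|/\kappa,\qquad|\tilde F|\le C|F| .
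\]
The Abelian modes of $\tilde F$ satisfy $|m\cdot\omega|<\kappa$, and its non-Abelian modes satisfy $|m\cdot\omega-2\theta|<\kappa$.
\end{lem}

\begin{proof}
The operator $LY=\partial Y+[Y,2\pi\theta J]$ multiplies Abelian modes by $2\pi i\,m\cdot\omega$, and non-Abelian modes by $2\pi i(m\cdot\omega-2\theta)$. Let $\mathcal P$ be the projection on the modes to be removed. For $T$ in its range, $Y=L^{-1}T$ satisfies $|Y|\le|T|/\kappa$. The map $e^Y$ conjugates our system to $2\pi\theta J+T+\mathcal N(T)$, where
\[
\mathcal N(T)=e^{\ad Y}F+\sum_{i\ge1}\frac{(\ad Y)^iT}{(i+1)!}.
\]
The map $-\mathcal P\mathcal N$ is a contraction of the ball $|T|\le2|F|$. Take its fixed point.
\end{proof}

Fix $H\ge1$. In the rest of this section, constants depend only on $H$.

\begin{prop}\label{step}
Let $\e>0$ be small, $\sigma=\e^{1/20}$ and $\sigma<h\le H$. Let $q\le\e^{-1/4}<Q$ be consecutive denominators of $\alpha$, and $\beta=q\alpha-p$. Let $G=2\pi\theta J+F$ have nonresonant rotation number $\rho$, with $|F|_h\le\e$.
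\begin{enumerate}
\item There are $\e'\le\exp(-\e^{-1/10})$ and a conjugacy $W$, holomorphic in $x$ on $\Delta_{h-\sigma}$, that takes $G$ to $2\pi\theta'J+F'$. We have $|F'|_{h-\sigma}\le\e'$ and $|\deg W|\le C\sigma\ln(1/\e')$.
\item There is a constant $C_1$ such that the following holds. Let $\vartheta\ge0$ satisfy $\bar h=h-\vartheta-C_1\sigma>0$, and assume that for $|k|\le Q/2$
\begin{equation}\label{hyp}
\eta_k\min\big\{1,\e^{-1/4}(\eta_k+|k\beta|/q)\big\}^{2\fl{|k|/q}}\ge\e^{1/4}e^{-2\pi\vartheta|k|}.
\end{equation}
Then in \emph{(1)} one can take $W=R_\psi V$ with $\psi$ real, $|V-\id|_{\bar h}\le C\e^{1/2}$ and $|\psi|_{\bar h}\le C\sigma\ln(1/\e')$.
\end{enumerate}
\end{prop}

Note that $Q>\sigma^{-5}$. Hence powers of $q$ and of $1/\sigma$ are absorbed in $e^{C\sigma^2Q}$, and $e^{-\sigma^3Q}\le\exp(-\e^{-1/10})$.

\subsection{Reduction to a periodic system}
Apply Lemma \ref{elim} with $\kappa=\e^{1/2}$. This uses a conjugacy $e^{Y_0}$ with $|Y_0|_h\le C\e^{1/2}$, which will be the rightmost factor of $W$. Absorb the mean of the Abelian part into $\theta$. We get $2\pi\theta J+F_1$ with $|F_1|_h\le C\e$. The Abelian modes of $F_1$ satisfy $0<|m\cdot\omega|<\e^{1/2}$, and its non-Abelian modes satisfy $|m\cdot\omega-2\theta|<2\e^{1/2}$.

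Let $m_*=(q,-p)$, so that $m_*\cdot\omega=\beta$. If $m\notin\Z m_*$ and $|k|\le Q/2$, then
\[
|m\cdot\omega|=|kp+lq+k\beta|/q\ge1/(2q)>4\e^{1/2}.
\]
So among the modes of $F_1$ with $|k|\le Q/4$, the Abelian ones lie in $\Z m_*$, and the non-Abelian ones lie in a single coset of $\Z m_*$.

Suppose first that there is no non-Abelian mode with $|k|\le\sigma^2Q$. Remove the Abelian modes with $|k|\le Q/4$ by a conjugacy $R_\psi$, with $|\psi|_h\le C\e Q$. What remains has norm at most $C\e e^{-2\pi\sigma^3Q+C\e Q}$ for $|\cdot|_{h-\sigma}$. Both (1) and (2) follow, with $\e'=e^{-\sigma^3Q}$.

From now on there is such a mode, and we take $\e'=e^{-\sigma Q/10}$. Let $m_0=(k_0,l_0)$ be an element of its coset with $|k_0|$ minimal. We assume $k_0\ge0$; the other case is symmetric, with $-m_*$ in place of $m_*$. Thus $k_0\le\min(q/2,\sigma^2Q)$. Put $\nu=2\theta-m_0\cdot\omega$. The given mode is $m_0+jm_*$ with $|j|q\le2\sigma^2Q$, so $|\nu|\le2\e^{1/2}+2\sigma^2/q$. Hence
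\begin{equation}\label{size}
k_0+qQ(|\nu|+\e)\le C\sigma^2Q .
\end{equation}
Split $F_1=F_0+F_\infty$, where $F_0$ contains the modes with $|k|\le Q/4$. Then
\begin{equation}\label{tail}
|F_\infty|_{h-\sigma}\le e^{-\sigma Q},\qquad|F_\infty|_0\le C\e e^{-\pi hQ/2}.
\end{equation}

Let $G_0=2\pi\theta J+F_0$. The rotation $R_{-m_0\cdot\xi/2}$ conjugates $G_0$ to a system $\mathcal M(s)$ that is an entire $1$-periodic function of $s=m_*\cdot\xi$ alone. Let $Z$ solve $\beta Z'=\mathcal MZ$, with $Z(0)=\id$. The matrix $R_{k_0x/2}Z(qx)$ solves a linear equation in $x$ with coefficient
\[
\pi k_0J+\frac q\beta\big(\pi\nu J+F_0(x,0)\big).
\]
By \eqref{size} and Gronwall's lemma,
\begin{equation}\label{gron}
\|Z(s)\|\le e^{C\sigma^2Q}\quad\text{on }\mathcal R=\{|\Re s|\le1,\ |\Im s|\le qh\}.
\end{equation}

We will use the following consequence of \eqref{size} and \eqref{tail}. Let $W_0$ be a product of rotations $R_{\pm m_0\cdot\xi/2}$, at most two in number, and of a holomorphic $U(s)=\pm U(s+1)$ that is bounded by $e^{C\sigma^2Q}$ on $\mathcal R$. Expanding $\Ad U$ in Fourier series in $s$, we get
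\begin{equation}\label{rem}
|\Ad(W_0)F_\infty|_{h-\sigma}\le e^{C\sigma^2Q-\sigma Q}\le e^{-\sigma Q/2}.
\end{equation}

\subsection{Proof of (1)}
Let $\ell=Q(|\nu|+\e)$, so that $\|\mathcal M/\beta\|\le C\ell$ for real $s$. Write $Z(1)=\pm e^N$, where $N\in\mathrm{sl}(2,\R)$ has eigenvalues in $\R$ or in $i[-\pi/2,\pi/2]$. These eigenvalues are $O(\ell)$, and $\|N\|\le Ce^{C\ell}$.

The Floquet matrix $U(s)=e^{sN}Z(s)^{-1}$ is periodic up to sign, and it conjugates $\mathcal M$ to $\beta N$. It is bounded by $e^{C\sigma^2Q}$ on $\mathcal R$. Its degree in $s$ is $O(\ell)$: the degree is at most $C(1+\ell)$, and it vanishes when $\ell$ is small. So $W_0=U(s)R_{-m_0\cdot\xi/2}$ has degree $O(\sigma^2Q)$. By \eqref{rem}, it takes $G_0+F_\infty$ to within $e^{-\sigma Q/2}$ of the constant $\beta N$.

It remains to normalize this constant. After a constant rotation, it has zero diagonal and off-diagonal entries with $|a_1|\ge|a_2|$. A constant diagonal conjugacy replaces these entries by $a_1/u$ and $ua_2$, and multiplies the error by at most $Cu$. Put $b=e^{-\sigma Q/8}$, and take the least $u\ge1$ such that $|a_1|/u\le\max(b,|a_1a_2|^{1/2})$. Then $u\le e^{\sigma Q/4}$, so the new error is $o(b)$.

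The new constant has norm at most $b$, or is a multiple of $J$, or is symmetric with norm larger than $b$. In the last case the system preserves a cone and has rotation number zero, which is excluded because $\rho$ is nonresonant. This proves (1).

\subsection{Proof of (2)}\label{sharp}
We reduce $G_0$ to a constant in another way, by two more eliminations.

\smallskip\noindent\emph{A weighted norm.}
All modes of $F_1$ have $|k|\ge k_0$, so $|\rho-\theta|\le C\e e^{-2\pi hk_0}$. With \eqref{hyp} at $k_0$, this gives
\[
|\nu|\ge\tfrac12\e^{1/4}e^{-2\pi\vartheta k_0},\qquad|\rho-\theta|\le C\e^{3/4}|\nu| .
\]
Put $\lambda=\min(1,4\e^{-1/4}|\nu|)$, so that $\lambda\ge e^{-2\pi\vartheta k_0}$.

Let $\mathcal L$ be the Lie algebra of systems with Abelian modes in $\Z m_*$ and non-Abelian modes in $m_0+\Z m_*$. The coefficients of $\overline\Xi$, $J$ and $\Xi$ have modes $m=\iota m_0+jm_*$, with $\iota=-1$, $0$ and $1$ respectively. Give such a mode the weight
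\[
e^{2\pi h|k|}\lambda^{|2j+\iota|},
\]
and call the resulting norm $|\cdot|_*$.

Since $0\le k_0\le q/2$, the numbers $k$ and $2j+\iota$ never have opposite signs, and $|k|\ge|2j+\iota|k_0$. So the weight is at least $e^{2\pi(h-\vartheta)|k|}$, and it equals $\exp|2\pi hk+(2j+\iota)\ln\lambda|$. The pair $(j,\iota)$ is additive under brackets, so the weight is submultiplicative and Lemma \ref{elim} applies to $|\cdot|_*$. Every mode of $F_0$ has $2j+\iota\ne0$. Therefore
\[
|F_0|_*\le C\e\lambda\le C\e^{3/4}|\nu| .
\]

\smallskip\noindent\emph{Second elimination.}
Apply Lemma \ref{elim} in $\mathcal L$, with $\kappa=\sigma|\nu|$. We get $Y_1$ with $|Y_1|_*\le\e^{1/2}$, and a system $2\pi(\theta+g_2)J+\Pi(f_2)$ whose perturbation has $|\cdot|_*$-norm at most $C\e\lambda$. The modes of $f_2$ lie in
\[
\Lambda=\{m_0+jm_*:\ |j\beta-\nu|<\sigma|\nu|\}.
\]
A conjugacy $R_{\psi_1}$ with $|\psi_1|_{h-\vartheta}\le C\e^{3/4}|\nu/\beta|$ leads to
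\[
2\pi\theta_1J+\Pi(f_3),\qquad f_3=e^{4\pi i\psi_1}f_2,\qquad|\theta_1-\theta|\le C\e^{3/4}|\nu| .
\]
If $\Lambda$ is empty, then $f_3=0$, and we take $Y_2=\psi_2=0$ below.

Otherwise let $K=\min_\Lambda|k|$. On $\Lambda$ the index $j$ is nonzero and of constant sign, and $|j|q/2\le|k|\le3|j|q/2$. It follows that
\[
q|\nu/\beta|\le4K,\qquad K\le C\sigma^2Q,\qquad K\le|k|\le(1+8\sigma)K\ \text{ on }\Lambda .
\]
In particular $|\psi_1|_{h-\vartheta}\le\sigma K$.

For $m\in\Lambda$ we have $\eta_k\le|m\cdot\omega-2\rho|\le|\nu|$ and $|k\beta|/q\le2|\nu|$. So the minimum in \eqref{hyp} is at most $\lambda$, and
\begin{equation}\label{div}
\eta_k\ge\e^{1/4}E_k,\qquad E_k=e^{-2\pi\vartheta|k|}\lambda^{-2\fl{|k|/q}} .
\end{equation}
On the other hand $|2j+1|-1\le2\fl{|k|/q}$, so the bound on $|\Pi(f_2)|_*$ gives
\begin{equation}\label{num}
\sum_{m\in\Lambda}|\hat f_2(m)|\,e^{2\pi(h-\vartheta)|k|}E_k^{-1}\le C\e .
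\end{equation}

Let $\mathcal E=\min_\Lambda E_k$ and $\kappa'=\min(|\nu|,\mathcal E)$. Since $\lambda^{-2}\le e^{2\pi\vartheta q}$, we have $E_k\le e^{C\sigma K}\mathcal E$ on $\Lambda$. Combining \eqref{num} with $|f_2|_{h-\vartheta}\le C\e^{3/4}|\nu|$, we get $|f_2|_{h-\vartheta}\le C\e^{3/4}\kappa'e^{C\sigma K}$. All modes of $f_2$ have $|k|\ge K$. So if $C_1$ is large enough,
\begin{equation}\label{f3}
|f_3|_{\bar h}\le C\e^{3/4}\kappa'e^{-4\pi\sigma K}.
\end{equation}

\smallskip\noindent\emph{Third elimination.}
The conjugacies used so far are bounded on the real torus and homotopic to the identity. Also $\mathcal E\ge e^{-4\pi hK}\ge e^{-\pi hQ/2}$. By \eqref{tail} and \eqref{f3}, we get $|\rho-\theta_1|\le C\e^{3/4}\mathcal E$.

Hence $|m\cdot\omega-2\theta_1|\ge\e^{1/4}\mathcal E/2$ on $\Lambda$, by \eqref{div}. On the rest of the coset, $|m\cdot\omega-2\theta_1|\ge\sigma|\nu|/2$. Apply Lemma \ref{elim} in $\mathcal L$, with the norm $|\cdot|_{\bar h}$ and $\kappa=\e^{1/4}\kappa'/2$. It removes the whole non-Abelian part, by a conjugacy $e^{Y_2}$ with
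\[
|Y_2|_{\bar h}\le C\e^{1/2}e^{-4\pi\sigma K}.
\]
A last conjugacy $R_{\psi_2}$, with $|\psi_2|_{\bar h}\le|\nu/\beta|$, gives a constant $2\pi\theta'J$ with $|\theta'-\theta|\le|\nu|$.

Put $\psi=\psi_1+\psi_2$, so that $|\psi|_{\bar h}\le C\sigma^2Q$. The total conjugacy of $G_0$ is
\[
W_0=R_{\psi_2}e^{Y_2}R_{\psi_1}e^{Y_1}=R_\psi V_0,\qquad V_0=e^{\Ad(R_{-\psi_1})Y_2}e^{Y_1},
\]
and $|V_0-\id|_{\bar h}\le C\e^{1/2}$.

\smallskip\noindent\emph{Back to the wide strip.}
Since $W_0$ is a product of exponentials of elements of $\mathcal L$, the matrix $U=R_{-m_0\cdot\xi/2}W_0R_{m_0\cdot\xi/2}$ depends only on $s$. It conjugates $\mathcal M$ to $\pi\nu'J$, where $\nu'=2\theta'-m_0\cdot\omega=O(|\nu|)$. Therefore
\[
U(s)=R_{\nu's/2\beta}\,U(0)\,Z(s)^{-1},\qquad\|U(0)\|\le2 .
\]
So $U$ is entire, and by \eqref{size} and \eqref{gron} it is bounded by $e^{C\sigma^2Q}$ on $\mathcal R$. By \eqref{rem}, $F'=\Ad(W_0)F_\infty$ satisfies $|F'|_{h-\sigma}\le\e'$. Taking $V=V_0e^{Y_0}$ completes the proof of Proposition \ref{step}. \qed

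\section{Proof of Theorems \ref{main}(1) and \ref{local}}

Start from a system $G_1=2\pi\theta_1J+F_1$ with $|F_1|_{h_1}\le\e_1$, and iterate Proposition \ref{step}. We use part (2) whenever \eqref{hyp} holds, for a value of $\vartheta$ fixed below. This produces $G_n$, $\e_n$, $\sigma_n$, $W_n$ and $h_{n+1}=h_n-\sigma_n$. Given $\bar h<h_1-\vartheta$, we take $\e_1$ so small that $h_n-\vartheta-C_1\sigma_n>\bar h$ for all $n$.

Suppose that part (2) applies for all $n\ge N$, so that $W_n=R_{\psi_n}V_n$. Put $\Psi_n=\sum_{N\le j<n}\psi_j$. Since $\ln(1/\e_j)$ at least doubles at each step, $|\Psi_n|_{\bar h}\le C\sigma_N\ln(1/\e_n)$. So $\tilde V_n=R_{-\Psi_n}V_nR_{\Psi_n}$ satisfies $|\tilde V_n-\id|_{\bar h}\le C\e_n^{1/3}$, and
\[
W_n\cdots W_N=R_{\Psi_{n+1}}\tilde V_n\cdots\tilde V_N .
\]
The products $\tilde V_n\cdots\tilde V_N$ converge for $|\cdot|_{\bar h}$, to a limit $V=\id+O(\e_N^{1/3})$. On the real circle, they conjugate the time-one map of $G_N$ to within $O(\e_{n+1})$ of $\mathrm{SO}(2,\R)$. Hence $V(\cdot,0)$ conjugates this time-one map to rotations. It remains to check \eqref{hyp}.

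\medskip\noindent\emph{Proof of Theorem \ref{local}.}
Let $G_1$ be the suspension of $A$ on a slightly smaller strip, and take $\vartheta=2\delta$. For $c$ small we have $\e_n^{1/4}\le\gamma/2$. By \eqref{bar}, the minimum in \eqref{hyp} is at least $e^{-\pi\delta q}$ when $|k|\ge q$. So \eqref{hyp} holds. Part (2) does not change the rotation number, so it applies at every step, and we can take $N=1$ and $B=V(\cdot,0)$. The bound on $\phi$ follows from the bound on $B$. \qed

\medskip\noindent\emph{Proof of Theorem \ref{main}(1).}
Choose $\vartheta>h_c$ and $h_1<h$ with $\bar h<h_1-\vartheta$. By almost reducibility, a conjugate of $A$ has a suspension $G_1$ with $\e_1$ as small as required. We have $2\rho(G_n)\equiv2\rho+d_n\alpha\pmod1$, where
\[
|d_n|\le|d_1|+C\sum_{j<n}\sigma_j\ln(1/\e_{j+1})=o(\ln(1/\e_n)).
\]
There is $c>0$ such that $\eta_k$, and also $\Theta_k$ for $k\neq0$, is at least $ce^{-2\pi\vartheta|k|}$.

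Take $n$ large and drop the index. Then $ce^{-4\pi\vartheta|d|}\ge2\e^{1/4}$, $|d|\le Q/4$ and $q\ge2$. The small divisors of $G_n$ are $\eta'_k=\eta_{k-d}$, and they satisfy $\eta'_k\ge\e^{1/4}e^{-2\pi\vartheta|k|}$. This is \eqref{hyp} for $|k|<q$. Now let $q\le|k|\le Q/2$, and let $\bar k$ be as in \eqref{bar}.

If $|\bar k|\le|d|$, then $\eta'_{\bar k}\ge2\e^{1/4}$. By \eqref{bar} the minimum in \eqref{hyp} equals $1$, and \eqref{hyp} holds.

If $|\bar k|>|d|$, then $\fl{|k-d|/q}=\fl{|k|/q}$, $q\le|k-d|<Q$ and $|k-d|\le2|k|$. So the left side of \eqref{hyp} is at least $\Theta_{k-d}\ge\e^{1/4}e^{-2\pi\vartheta|k|}$.

Thus part (2) applies for all large $n$. Composing the conjugacies, we get a conjugacy to rotations that is holomorphic on $\Delta_{\bar h}$. After multiplication on the left by a suitable $R_{dx/2}$, it has degree zero and takes values in $\SL$. \qed

\section{Counterexamples}

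\subsection{An Anosov--Katok construction}
Let $\|\cdot\|$ denote either the $C^r$ norm or $\|\cdot\|_h$.

\begin{lem}\label{AK}
Let $\rho$ be nonresonant. Suppose there are entire maps $W_i:\T\to\SL$, homotopic to a constant, such that
\[
\|W_i\|_0\to\infty,\qquad\|W_i(\cdot+\alpha)^{-1}R_\rho W_i-R_\rho\|\to0 .
\]
Then arbitrarily close to $R_\rho$ there is a cocycle with rotation number $\rho$ and unbounded iterates. In the analytic case it is almost reducible on $\Delta_h$.
\end{lem}

\begin{proof}
Let $B_0=\id$, $B_n=W_{i_n}B_{n-1}$ and $A_n=B_n(\cdot+\alpha)^{-1}R_\rho B_n$. Taking $i_n$ large makes $\|A_n-A_{n-1}\|$ as small, and $\|B_n\|_0$ as large, as we wish.

The closed subgroup of $\T^2$ generated by $(\alpha,2\rho)$ is not a graph over the first factor, because $\rho$ is nonresonant. So it contains a point $(0,2\zeta)$ with $\|2\zeta\|_\T\ge1/3$. The iterates of $A_n$ then accumulate on $\pm B_n^{-1}R_\zeta B_n$, whose supremum norm is at least $\frac12\|B_n\|_0^2-1$. We can thus arrange that some iterate of $A_n$ has norm larger than $n$.

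Choose the later terms so that this remains true for $A=\lim A_n$, and so that $\|B_n(\cdot+\alpha)AB_n^{-1}-R_\rho\|\le1/n$. By continuity, $\rho(\alpha,A)=\rho$.
\end{proof}

For a constant $P\in\SL$, let $W=R_{kx/2}PR_{-kx/2}$. Then
\[
W(x+\alpha)^{-1}R_\rho W(x)-R_\rho=R_{k(x+\alpha)/2}\big(P^{-1}R_{\rho-k\alpha/2}P-R_{\rho-k\alpha/2}\big)R_{-kx/2}.
\]
This is a trigonometric polynomial of degree at most $|k|$ and of size $O(\|P\|^2\eta_k)$. Let $\|P\|\to\infty$ slowly along a suitable sequence of $k$. Lemma \ref{AK} then proves Theorem \ref{finite}(2), and also Theorem \ref{main}(2) when $h<\delta$.

\subsection{End of the proof of Theorem \ref{main}(2)}
Increasing $h$ slightly, we may assume that $\delta<h<h_c$. Take $h'>h$ and a sequence $|k|\to\infty$ with $\Theta_k\le e^{-2\pi h'|k|}$. We assume $k>0$; the other case is symmetric. With $p/q$ as in \eqref{hc}, let $\beta=q\alpha-p$ and $m_*=(q,-p)$. Write $k=k_0+jq$ with $0\le k_0<q$ and $j\ge1$. Note that $j\ln q=o(k)$, that $(2j+1)|\bar k|\le k$, and that $\eta_{\bar k}\ge ce^{-2\pi h|\bar k|}$.

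We have $\eta_k<|\beta|/4$ for large $k$. Indeed, otherwise $\eta_{\bar k}\le9j\eta_k$, and \eqref{bar} would give
\[
\Theta_k\ge(\eta_{\bar k}/9j)(\eta_{\bar k}/2)^{2j}\ge e^{-2\pi hk-o(k)}.
\]
It follows that $\eta_{\bar k}\le3j|\beta|$.

Choose $m=(k,l)$ with $|m\cdot\omega-2\rho|=\eta_k$, and put $m_0=m-jm_*$. Consider the systems
\[
G_\theta=2\pi\theta J+\Pi(a_0e_{m_0}+a_1e_{m_0-m_*}),\qquad a_0=\frac{e^{-2\pi hk_0}}q,\quad a_1=\frac{e^{-2\pi h(q-k_0)}}q .
\]
The perturbation has norm $2/q$ for $|\cdot|_h$. Moreover $a=\max(a_0,a_1)$ satisfies $a\le C\eta_{\bar k}/q\le Cj|\beta|/q$.

Conjugate by $R_{-m_0\cdot\xi/2}$, and use the complex coordinate $z$ on $\R^2$. We get the periodic Dirac equation
\[
\beta z'(s)=i\pi\nu z+2(a_0+a_1e^{-2\pi is})\bar z,\qquad\nu=2\theta-m_0\cdot\omega .
\]
By the oscillation theory of such equations \cite{W}, the set of $\nu$ with $2\rho(G_\theta)=m\cdot\omega$ is an interval $[\nu^-,\nu^+]$. Its endpoints are two eigenvalues, counted with multiplicity, for the condition $z(s+1)=(-1)^jz(s)$. They satisfy $\nu^\pm=j\beta+O(a)$. Let $\Gamma=\nu^+-\nu^-$.

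\begin{lem}\label{gap}
We have $\Gamma\ge e^{-2\pi hk-o(k)}(j|\beta|)^{-2j}$.
\end{lem}

\begin{proof}
Complexify the equation, and expand $(z,\bar z)$ as $\sum_l(u_{2l},-iu_{2l+1})e^{\pi i(j-2l)s}$. The eigenvalue problem becomes
\[
t_nu_{n+1}+t_{n-1}u_{n-1}+d_nu_n=\nu u_n,
\]
where $t_{2l}=2a_0/\pi$, $t_{2l+1}=2a_1/\pi$ and $d_{2l}=-d_{2l+1}=(j-2l)\beta$. Let $u$ and $v$ be real orthonormal eigenvectors for $\nu^+$ and $\nu^-$. Summation by parts gives
\[
t_n|u_nv_{n+1}-u_{n+1}v_n|\le\Gamma\qquad\text{for all }n.
\]

The sequences $(d_n-j\beta)u_n$ and $(d_n-j\beta)v_n$ have $\ell^2$ norm $O(a)$. So $u$ and $v$ have norm at most $1/10$ outside the interval $[-w,2j+1+w]$, where $w=Ca/|\beta|\le Cj/q$. By the Cauchy--Binet formula, there are $n_1<n_2$ in this interval such that $y_n=u_{n_1}v_n-v_{n_1}u_n$ satisfies $|y_{n_2}|\ge c/j$.

We have $y_{n_1}=0$ and $t_{n_1}|y_{n_1+1}|\le\Gamma$. Also, $y$ solves the recurrence for $\nu^+$ with an error at most $\Gamma$. On our interval, $t_n$ and $|d_n-\nu^+|$ are at most $Cj|\beta|$. By induction,
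\[
\frac cj\le|y_{n_2}|\le\frac\Gamma{j|\beta|}\prod_{n_1\le n<n_2}\frac{Cj|\beta|}{t_n},
\]
where all factors in the product are at least $1$. There are at most $2w$ indices outside $[0,2j]$, and they contribute at most $e^{Cwq}=e^{o(k)}$. The indices $0\le n\le2j$ contribute at most $e^{o(k)}(j|\beta|)^{2j+1}e^{2\pi hk}$, because $a_0^{j+1}a_1^j=q^{-2j-1}e^{-2\pi hk}$.
\end{proof}

Since $\Theta_k\ge\eta_k(j|\beta|)^{2j}$, the lemma shows that $\Gamma/\eta_k\to\infty$.

Choose $\theta=\rho+O(a)$ with $\rho(G_\theta)=\rho$. As $0<\eta_k<|\beta|/4$, the monodromy of the Dirac equation is elliptic. Floquet theory gives an entire $W$, homotopic to a constant, that conjugates $G_\theta$ to $2\pi\rho J$. On the real torus, the norm of $W$ depends only on $s$. The time-one map $W(x+\alpha,0)^{-1}R_\rho W(x,0)$ is $O(1/q)$-close to $R_\rho$ on $\Delta_h$.

The same $W$ takes $G_{\theta'}$ to $2\pi\rho J+2\pi(\theta'-\theta)WJW^{-1}$. The vector field $WJW^{-1}$ turns every direction with speed at least $\|W\|^{-2}$. Hence
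\[
|\rho(G_{\theta'})-\rho|\ge|\theta'-\theta|\,\|W(\cdot,0)\|_0^{-2}.
\]
Let $\theta'$ correspond to the endpoint $\nu^\pm$ that is farther from $\nu$. We obtain $\|W(\cdot,0)\|_0^2\ge\Gamma/(2\eta_k)\to\infty$, and Lemma \ref{AK} applies. \qed

\subsection{Proof of Theorem \ref{schr}(2)}
Here $\alpha$ may be rational. Let $\mu(\alpha,v)$ be the measure of the set of $E$ at which the Lyapunov exponent, averaged over $x$, vanishes. For $\alpha=p/q$, the spectrum $\Sigma(x)$ of the periodic operator is a union of bands $I_1(x),\dots,I_q(x)$, each of length at most $2\pi/q$. The endpoints of $I_j(x)$ are the $j$-th eigenvalues of the periodic and antiperiodic $q\times q$ matrices. In this case $\mu(p/q,v)=|\bigcap_x\Sigma(x)|$.

We use two semicontinuity properties, in the spirit of \cite{AD}:
\begin{itemize}
\item[(a)] $\mu$ is upper semicontinuous on $\T\times C^0(\T,\R)$;
\item[(b)] if $p/q\to\alpha$ and $q\to\infty$, then $\sup_x|\Sigma(x)|\le\mu(\alpha,v)+o(1)$.
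\end{itemize}
In both cases the moments of the densities of states converge. In (b) they are Riemann sums for the moments of the limit. By the Thouless formula, the Lyapunov exponents then converge in $L^1_{\rm loc}(dE)$. Their zero sets are uniformly bounded, so the measures of these sets are upper semicontinuous.

\begin{lem}\label{C1}
Let $v$ and $u$ be real trigonometric polynomials, $\alpha\in\T$ and $0<a\le1$. Let $p/q\to\alpha$ with $q\to\infty$. For a suitable choice of sign, there is a trigonometric polynomial $\tilde v$, arbitrarily $C^1$-close to $v\pm aq^{-1}u(x)\sin2\pi qx$, such that
\[
\mu(p/q,\tilde v)\le\Big(1-\frac a{2\pi}\Big)\mu(\alpha,v)+4a\|u-1\|_{L^1}+o(1).
\]
\end{lem}

\begin{proof}
Let $x_\pm=\pm1/(4q)$, so that $\sin2\pi qx=\pm1$ on the orbit of $x_\pm$. Let $I_j^\pm$ be the bands of $v$ at $x_\pm$, and put $\ell_j=\frac12(|I_j^+|+|I_j^-|)$. By (b), $\sum\ell_j\le\mu(\alpha,v)+o(1)$.

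For each $j$, the two sets $(I_j^+\pm a/q)\cap(I_j^-\mp a/q)$ have length at most $\ell_j$. For one of them, the centers of the two intervals are at least $2a/q$ apart. Its length is then at most $\max(0,\ell_j-2a/q)\le(1-a/\pi)\ell_j$. So for one choice of sign, the sum of these lengths over $j$ is at most $(1-a/2\pi)\sum\ell_j$.

These translated bands correspond to $u=1$. By Lidskii's inequality, the total displacement of the eigenvalues of a Hermitian matrix is at most the trace norm of the perturbation. So passing to the given $u$ moves the band edges by at most $2a\|u-1\|_{L^1}+o(1)$ in total, at each of $x_\pm$. Hence, for the bands $\tilde I_j$ of $\tilde v$, the sum $\sum_j|\tilde I_j(x_+)\cap\tilde I_j(x_-)|$ obeys the bound in the statement.

Finally, perturb $\tilde v$ so that the periodic and antiperiodic eigenvalues at $x=0$ are simple. By analyticity, two bands then meet for only finitely many $(x,E)$. Let $E\in\bigcap_x\Sigma(x)$ be different from these energies. The closed sets $\{x:E\in\tilde I_j(x)\}$ are disjoint and cover $\T$, so one of them is all of $\T$. Thus $\mu(p/q,\tilde v)\le\sum_j|\tilde I_j(x_+)\cap\tilde I_j(x_-)|$.
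\end{proof}

By (a) and Baire's theorem, it suffices to show that $\{\mu<60\kappa\}$ is dense in $\T\times C^1(\T,\R)$ for each $0<\kappa<1$. Fix $\alpha_0$, a trigonometric polynomial $v_0$, and $0<\e<1$. Take $N$ large, and put $b=\kappa/\sqrt N$, $a=\e b/2\pi$ and $Z_0=1$.

For $n=1,\dots,N$, apply Lemma \ref{C1} to $(\alpha_{n-1},v_{n-1})$ with $u=\Re Z_{n-1}$. We use a rational $\alpha_n$ very close to $\alpha_{n-1}$, with a very large denominator $q_n>\deg Z_{n-1}$. Call the resulting potential $v_n$. With the sign given by the lemma, set
\[
Z_n=Z_{n-1}(1\pm ib\cos2\pi q_nx).
\]
Then $|Z_n|^2\le e^{\kappa^2}$ and $\int Z_n=1$, so $\|Z_n-1\|_{L^1}\le(e^{\kappa^2}-1)^{1/2}\le2\kappa$. Up to errors that we can make arbitrarily small, $v_n-v_{n-1}$ vanishes, and
\[
v_n'-v_{n-1}'=\e\,\Im(Z_n-Z_{n-1}),\qquad\mu(\alpha_n,v_n)\le\Big(1-\frac a{2\pi}\Big)\mu(\alpha_{n-1},v_{n-1})+8a\kappa .
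\]
The first relation telescopes, giving $\|v_N-v_0\|_{C^1}\le2\e$. The second gives
\[
\mu(\alpha_N,v_N)\le e^{-Na/2\pi}\mu(\alpha_0,v_0)+51\kappa .
\]
Since $Na=\e\kappa\sqrt N/2\pi$, this is less than $60\kappa$ for large $N$. \qed

\end{document}
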